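\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\fin}{\hfill$\lhd$}

\title{Random walk speed and Hilbert compression\\ of the Grigorchuk group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be the first Grigorchuk group, let $\lambda$ be the real root of
$x^3=x^2+2x+4$, and put $\gamma=\log 2/\log\lambda=0.7674\ldots$. We show that
every simple random walk $\{W_t\}_{t=0}^\infty$ on $G$ satisfies
$t^{1/(2\gamma)}\lesssim \E|W_t|\lesssim (t\log t)^{1/(2\gamma)}$, so that the
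speed exponent of $G$ is $1/(2\gamma)=0.6515\ldots$. We also show that the
Hilbert compression exponent of $G$ is $\frac12$. The $L_p$ compression exponent
equals $\frac12$ for $1\le p\le 2$, exceeds $\frac12$ for $p>2$, and tends to
$\gamma$ as $p\to\infty$. The proofs combine the martingale method of Naor and
Peres with a new upper bound on word length in $G$. This bound also shows that
the ball of radius $n$ in $G$ has $\exp(\Theta(n^\gamma))$ elements, which
sharpens a theorem of Erschler and Zheng and gives it an elementary proof.
\end{abstract}

\section{Introduction}

Consider a group $\Gamma$ with a finite symmetric generating set. We write $|g|$
for word length, and $d(x,y)=|x^{-1}y|$. The notation $\lesssim$, $\gtrsim$,
$\asymp$ hides positive constant factors. Following Guentner and
Kaminker~\cite{GK}, the {\em compression exponent} $\alpha_X^*(\Gamma)$ of
$\Gamma$ in a Banach space $X$ is the supremum of those $\alpha\ge0$ for which
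some Lipschitz map $F:\Gamma\to X$ satisfies
$\|F(x)-F(y)\|\gtrsim d(x,y)^\alpha$. We abbreviate
$\alpha_p^*=\alpha_{L_p}^*$, and call $\alpha_2^*(\Gamma)$ the {\em Hilbert
compression exponent}. The {\em speed exponent} $\beta^*(\Gamma)$ is the supremum
of those $\beta\ge 0$ for which the simple random walk on some Cayley graph of
$\Gamma$ satisfies $\E|W_t|\gtrsim t^\beta$.

The two exponents are linked through martingales. Naor and Peres~\cite{NP08}
controlled the image of a random walk under a cocycle by splitting it into a
forward and a backward martingale. Their theorem is the equivariant counterpart
of a result of Austin, Naor and Peres~\cite{ANP}, by which every amenable group
satisfies
\begin{equation}\label{eq:ANP}
\alpha_p^*(\Gamma)\le\frac1{2\beta^*(\Gamma)}\qquad(2\le p<\infty).
\end{equation}
Both exponents have since been computed for many wreath
products~\cite{NP08,NP11}, and for groups designed to have prescribed
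behavior~\cite{BZ}. In these groups there is an explicit estimate for the word
metric.

Here we compute them for the first Grigorchuk group $G$, the original example of
a group of intermediate growth~\cite{Gri}. This is the group of automorphisms of
the tree of finite binary words generated by the set $S=\{a,b,c,d\}$, where $a$
changes the first letter and
\[
b(0w)=0a(w),\quad c(0w)=0a(w),\quad d(0w)=0w,\qquad
b(1w)=1c(w),\quad c(1w)=1d(w),\quad d(1w)=1b(w).
\]
Throughout, $\eta$ is the real root of $x^3+x^2+x=2$, and
\[
\lambda=\frac2\eta=2.4675\ldots,\qquad
\gamma=\frac{\log2}{\log\lambda}=0.7674\ldots.
\]

Erschler~\cite{Ers} showed that random walk on $G$ is faster than diffusive.
In the other direction, the entropy estimates of Matte Bon~\cite{MB1,MB2} yield
$\E|W_t|\le t^{3/4+o(1)}$. To our knowledge neither the speed exponent nor the
Hilbert compression exponent of $G$ had been determined. Our first result is
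proved in Section~\ref{sec:speed}.

\begin{thm}\label{thm:speed}
Let $\{W_t\}_{t=0}^\infty$ be the random walk on $G$, started at the identity,
whose steps have a symmetric law $\mu$ with finite generating support. Then for
all $t\ge2$,
\begin{equation}\label{eq:speed}
t^{\frac1{2\gamma}}\lesssim\E|W_t|\lesssim(t\log t)^{\frac1{2\gamma}},
\end{equation}
with constants depending on $\mu$. In particular
$\beta^*(G)=\frac1{2\gamma}=0.6515\ldots$.
\end{thm}

The lower bound in~\eqref{eq:speed} is a routine consequence of the contraction
estimate of Bartholdi~\cite{Bar98}, and we include it for completeness. The new
assertion is the upper bound.

By~\eqref{eq:ANP} we have $\alpha_p^*(G)\le\gamma$ for $p\ge2$. This bound turns
out to be sharp in the limit $p\to\infty$, but not for Hilbert space.

\begin{thm}\label{thm:compression}
For $1\le p\le2$ we have $\alpha_p^*(G)=\frac12$. For $2<p<\infty$,
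\begin{equation}\label{eq:compression}
\frac12<\gamma-\frac{2\gamma-1}{p}\le\alpha_p^*(G)\le
\min\left\{1-\frac1p,\ \gamma\right\}.
\end{equation}
\end{thm}

Thus~\eqref{eq:ANP} is strict for $G$ when $p=2$. The first amenable group with
this feature was constructed by Austin~\cite{Aus}.

Both theorems rest on an estimate for the word metric. Let $V_k=\{0,1\}^k$. The
{\em section} of a tree automorphism $g$ at $v\in V_k$ is the automorphism $g_v$
defined by $g(vw)=g(v)g_v(w)$. For $g\in G$ put
\[
N_k(g)=\big|\{v\in V_k:\ g_v\notin\{e,a,b,c,d\}\}\big|.
\]

\begin{thm}\label{thm:length}
Every $g\in G$ satisfies
\[
|g|\lesssim1+\sum_{k=0}^\infty\min\left\{\lambda^k,\ 2^kN_k(g)\right\}.
\]
\end{thm}

Bartholdi and Erschler~\cite{BE} found a substitution which, at cost
$O(\lambda^k)$, places essentially the {\em same} element at all vertices of
level $k$. We show that at a comparable cost one can choose {\em independently}
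at each vertex whether or not to place it. The reason is that a choice at level
$k+m$ can be reduced to $O(2^m)$ choices at level $k$, and $2^m$ is negligible
next to $\lambda^m$.

This has a consequence for volume growth. Bartholdi~\cite{Bar98} proved that the
ball of radius $n$ in $G$ has at most $\exp(Cn^\gamma)$ elements. After earlier
lower bounds in~\cite{Gri,Leo,Bar01}, Erschler and Zheng~\cite{EZ} proved the
lower bound $\exp(n^{\gamma-o(1)})$ by constructing measures with nontrivial
Poisson boundary. We remove the error term, and our proof does not use their
theorem.

\begin{cor}\label{cor:growth}
For $n\ge1$ we have $\log|\{g\in G:\ |g|\le n\}|\asymp n^\gamma$.
\end{cor}

Theorem~\ref{thm:length} and Corollary~\ref{cor:growth} are proved in
Section~\ref{sec:length}. The embeddings for Theorem~\ref{thm:compression} are
constructed in Section~\ref{sec:embed}, and the upper bounds are proved in
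Section~\ref{sec:convex}. Section~\ref{sec:open} lists what remains open.

\section{Word length and sections}\label{sec:length}

From now on $|\cdot|$ is word length with respect to $S$. Automorphisms act on
the left, so that $(gh)_v=g_{h(v)}h_v$, and $[x,y]=xyx^{-1}y^{-1}$. If $g$ fixes
$V_1$ we write $g=(g_0,g_1)$. Thus $b=(a,c)$, $c=(a,d)$, $d=(e,b)$, and
$a(g_0,g_1)a=(g_1,g_0)$. For $U\subseteq V_k$ let $\iota_U(g)$ be the
automorphism that fixes $V_k$ pointwise, has section $g$ at the vertices of $U$,
and has trivial section at the other vertices of $V_k$. We write
$\iota_v=\iota_{\{v\}}$.

We use the following known facts. For the first three see
\cite[Chapter VIII]{dlH}.
\begin{enumerate}
\item[(G1)] $G$ is an infinite amenable torsion group. It acts transitively on
each $V_k$ and contains all sections of its elements. The sets $A=\{e,a\}$ and
$B=\{e,b,c,d\}$ are subgroups, the generators are involutions, and
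$G/[G,G]\cong(\Z/2\Z)^3$ with basis $a,b,c$.
\item[(G2)] The normal closure $K$ of $[a,b]$ has finite index in $G$, and
$\iota_v(K)\subseteq K$ for every vertex $v$.
\item[(G3)] (Lysenok~\cite{Lys}.) The substitution $a\mapsto aca$,
$b\mapsto d$, $c\mapsto b$, $d\mapsto c$ defines an endomorphism $\sigma$ of
$G$. It satisfies $\sigma(g)=(\theta(g),g)$, where $\theta:G\to G$ is a
homomorphism that is trivial on $K$.
\item[(G4)] (Bartholdi~\cite{Bar98}.) There is a weighted word length $\ell$ on
$G$, with $\ell(g)\asymp|g|$, such that
$\ell(g_0)+\ell(g_1)\le\eta\,\ell(g)+O(1)$ for all $g\in G$.
\end{enumerate}
Iterating (G4) gives
\begin{equation}\label{eq:contraction}
\sum_{v\in V_k}|g_v|\lesssim\eta^k|g|+2^k.
\end{equation}
By (G3), $\sigma^k(g)$ fixes $1^k$ and has section $g$ there, and
$\sigma^k(g)=\iota_{1^k}(g)$ when $g\in K$. Applying the substitution $k$ times
turns $a$ into a word of length $2^{k+1}-1$, and turns $b,c,d$ into single
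letters.

The Schreier graph of $G$ on $V_k$ is well known to be a segment. To
parametrize it, define bijections $h_k:V_k\to\{0,\ldots,2^k-1\}$ by
\[
h_0(\emptyset)=0,\qquad h_{k+1}(v1)=h_k(v),\qquad
h_{k+1}(v0)=2^{k+1}-1-h_k(v).
\]
The {\em ends} of $V_k$ are $1^k$ and $1^{k-1}0$, where $h_k$ equals $0$ and
$2^k-1$ respectively.

\begin{lem}\label{lem:segment}
Let $k\ge1$, $v\in V_k$ and $s\in S$.
\begin{enumerate}
\item[(i)] If $s_v\neq e$ then $s(v)=v$, and either $v=1^k$ and $s_v\in B$, or
$v=1^{k-1}0$ and $s_v=a$.
\item[(ii)] $|h_k(s(v))-h_k(v)|\le1$. Any two vertices with consecutive values
of $h_k$ are exchanged by some generator.
\item[(iii)] $\lfloor h_{k+n}(vw)/2^k\rfloor=h_n(w)$ for all $w\in V_n$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is immediate from the definition of the generators, and (iii) follows
by induction on $n$. The inequality in (ii) is clear for $k=1$. To pass from $k$
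to $k+1$, write $s(vx)=s(v)s_v(x)$ with $x\in\{0,1\}$. If $s_v\ne a$ then
$s_v(x)=x$ and the induction hypothesis applies. If $s_v=a$ then by (i) the
values $2^k-1$ and $2^k$ are exchanged. The last assertion of (ii) now follows
from transitivity.
\end{proof}

Suppose that $g=s_n\cdots s_1$ with $s_j\in S$. We call the sequence
$v_j=s_j\cdots s_1(v)$, $0\le j\le n$, the {\em trajectory} of $v$. Since
$g_v=(s_n)_{v_{n-1}}\cdots(s_1)_{v_0}$, part (i) shows that for $k\ge1$,
\begin{equation}\label{eq:ends}
g_v\notin B\implies\text{the trajectory visits }1^{k-1}0,\qquad
g_v\notin A\implies\text{it visits }1^k.
\end{equation}
In particular $N_k(g)=0$ once $2^k-1>|g|$.

Theorem~\ref{thm:length} follows from the next proposition. Put $L=[K,K]$. As
$K$ is a finitely generated torsion group, $L$ has finite index in $G$. It is
normal in $G$, and $\iota_v(L)\subseteq L$ for every $v$ by (G2).

\begin{prop}\label{prop:pattern}
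For each $f\in L$ there is $C_f<\infty$ such that for all $k\ge0$ and
$U\subseteq V_k$,
\[
|\iota_U(f)|\le C_f\min\left\{\lambda^k,\ 2^k|U|\right\}.
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:length}]
The five elements of $A\cup B$ are distinct modulo $[G,G]$, so there is a
transversal for $G/L$ containing them. Let $\bar g$ be the representative of
$gL$. Let $g^{(k)}$ be the tree automorphism that acts on $V_k$ as $g$ does and
has section $\overline{g_v}$ at each $v\in V_k$. Then $g^{(0)}=\bar g$, and
$g^{(k)}=g$ for large $k$. Hence $g=\bar g\,p_0p_1p_2\cdots$, where
$p_k=(g^{(k)})^{-1}g^{(k+1)}$ and all but finitely many factors are trivial.

The automorphism $p_k$ fixes $V_k$ pointwise. Its section at $v\in V_k$ is
$\bar x^{-1}x^{(1)}$, where $x=g_v$. As $x$ ranges over $G$, the elements
$\bar x^{-1}x^{(1)}$ range over a finite set $\Phi$. We have $\Phi\subseteq L$,
because $\bar x^{-1}x\in L$ and
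$x^{-1}x^{(1)}=(x_0^{-1}\overline{x_0},\,x_1^{-1}\overline{x_1})\in L$.
Moreover $\bar x^{-1}x^{(1)}=e$ when $x\in A\cup B$, since this set is closed
under taking sections. So $p_k=\prod_{f\in\Phi}\iota_{U_f}(f)$ for sets
$U_f\subseteq V_k$ with $|U_f|\le N_k(g)$, and Proposition~\ref{prop:pattern}
applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
The upper bound is the theorem of Bartholdi~\cite{Bar98}. For the lower bound
fix $f\in L\setminus\{e\}$. The $2^{2^k}$ elements $\iota_U(f)$,
$U\subseteq V_k$, are distinct and have length at most $C_f\lambda^k$, and
$2^k=(\lambda^k)^\gamma$.
\end{proof}

To prove Proposition~\ref{prop:pattern} we need the following lemma, whose
substitution is taken from~\cite{BE}. Call a vertex {\em even} or {\em odd}
according to the parity of its number of zeros.

\begin{lem}\label{lem:diagonal}
For $f\in[G,G]$ and $k\ge0$ there is $D_k(f)\in G$ which fixes $V_k$ pointwise,
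has section $f$ at the even vertices of $V_k$ and section $afa$ at the odd ones,
and satisfies $|D_k(f)|\le C'_f\lambda^k$. Here $C'_f$ depends only on $f$.
\end{lem}

\begin{proof}
Consider words in the three letters $\mathsf x=ab$, $\mathsf y=ac$,
$\mathsf z=ad$, without inverses. These elements generate $G$ as a group, hence
as a monoid since $G$ is torsion. Their images form a basis of $G/[G,G]$. So $f$
is represented by a word $w$ in which the number $n(w)$ of letters $\mathsf x$
is even. Define a substitution by
\[
\zeta(\mathsf x)=\mathsf{xzy},\qquad\zeta(\mathsf y)=\mathsf{xx},\qquad
\zeta(\mathsf z)=\mathsf{yy}.
\]
It preserves the parity of $n(w)$. If $\mathsf x,\mathsf y,\mathsf z$ are given
weights $1,\eta,\eta^2$, then $\zeta$ multiplies total weight by $\lambda$,
because $1+\eta+\eta^2=2/\eta=\lambda$. Thus $\zeta^k(w)$ has length
$O_f(\lambda^k)$.

Let $\tau(g)=(aga,g)$ and $\omega=(a,a)a$. Then $\tau$ is a homomorphism into
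the automorphism group of the tree, and $\omega$ is an involution commuting with
its image. Direct computation gives
\[
abadac=(b,aba)a=\tau(ab)\omega,\qquad abab=(ca,ac)=\tau(ac),\qquad
acac=(da,ad)=\tau(ad).
\]
So $\zeta(w')=\tau(w')\omega^{n(w')}$ as automorphisms, for every word $w'$.
Let $D_k(f)$ be the element represented by $\zeta^k(w)$. Then $D_0(f)=f$ and
$D_{k+1}(f)=(aD_k(f)a,D_k(f))$. The assertion on sections follows by induction,
since for $k\ge1$ the generator $a$ reverses the parity of every vertex of
$V_k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pattern}]
We begin with the bound $2^k|U|$, for which it suffices to treat $U=\{v\}$ and
$k\ge1$. Walking along the segment from $1^k$ to $v$ gives $g\in G$ with
$g(1^k)=v$ and $|g|<2^k$. Each step moves the current vertex, so $g_{1^k}=e$ by
Lemma~\ref{lem:segment}(i). Therefore $\iota_v(f)=g\sigma^k(f)g^{-1}$, which has
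length at most $2^{k+1}(|f|+1)$.

We turn to the bound $\lambda^k$. Since $\iota_U$ is a homomorphism, we may
assume that $f$ is a commutator of two elements of $K$. Some commutator of this
form moves a vertex, say of level $m_0$, and its conjugates in $G$ have the same
form. By transitivity there is a finite set $T\ni f$ of such commutators with
the property that every vertex of level at least $m_0$ is moved by some member
of $T$. Put
\[
M(k)=\max\left\{|\iota_U(t)|:\ t\in T,\ U\subseteq V_k\right\},
\]
and fix $m\ge m_0$ so large that $2^{m+3}\le\lambda^m/2$.

Let $t=[x,y]\in T$ with $x,y\in K$, let $u\in V_m$, and choose $r\in T$ with
$r(u)\ne u$. The element $r\,\iota_u(x)^{-1}r^{-1}$ is supported below $r(u)$,
so it commutes with $\iota_u(x)$ and $\iota_u(y)$. This gives the classical
double commutator identity
\begin{equation}\label{eq:double}
\big[[\iota_u(x),r],\iota_u(y)\big]=[\iota_u(x),\iota_u(y)]=\iota_u(t).
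\end{equation}
We use it in parallel below all vertices of level $k$. Let $U'\subseteq V_k$
consist of vertices of one parity $\e\in\{0,1\}$, and put
\[
P=D_k\big(a^\e\iota_u(x)a^\e\big),\qquad Q=D_k\big(a^\e\iota_u(y)a^\e\big).
\]
Lemma~\ref{lem:diagonal} applies here because $K$ is a normal subgroup contained
in $[G,G]$. The elements $P$, $Q$ and $\iota_{U'}(r)$ fix $V_k$ pointwise, so
their commutators can be computed section by section. At $v\in U'$ their
sections are $\iota_u(x)$, $\iota_u(y)$ and $r$. At $v\notin U'$ the section of
$\iota_{U'}(r)$ is trivial. Hence by~\eqref{eq:double},
\begin{equation}\label{eq:parallel}
\big[[P,\iota_{U'}(r)],Q\big]=\iota_{\{vu:\ v\in U'\}}(t).
\end{equation}
The left hand side has length at most $4M(k)+4|P|+2|Q|\le4M(k)+C\lambda^k$.
Here $C$ depends only on $T$ and $m$, since only finitely many elements are fed
into $D_k$.

Any $U\subseteq V_{k+m}$ splits into $2^{m+1}$ sets as in~\eqref{eq:parallel},
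according to the last $m$ letters and the parity of the first $k$ letters.
Consequently
\[
M(k+m)\le2^{m+3}M(k)+2^{m+1}C\lambda^k,\qquad\text{and so}\qquad
\frac{M(k+m)}{\lambda^{k+m}}\le\frac12\cdot\frac{M(k)}{\lambda^k}+C.
\]
It follows that $M(k)/\lambda^k$ is bounded.
\end{proof}

\section{The speed of random walks on $G$}\label{sec:speed}

In this section we prove Theorem~\ref{thm:speed}. Let $g_1,g_2,\ldots$ be
independent with law $\mu$, and let $R$ be the largest length of an element in
the support of $\mu$. The product $Z_t=g_t\cdots g_1$ has the same law as $W_t$.
If $v_0$ is uniform on $V_k$ and independent of the $g_j$, then $v_j=Z_j(v_0)$
is a stationary reversible Markov chain on $V_k$. Denote its transition operator
by $P_k$.

\begin{proof}[Proof of the upper bound in~\eqref{eq:speed}]
We decompose the motion along the segment into two martingales, as
in~\cite{NP08}; this device goes back to~\cite{LZ,NPSS}. Write $h=h_k$ and
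$\varphi=P_kh-h$, so that $|\varphi|\le R$. Put
\[
\xi_j=h(v_j)-h(v_{j-1})-\varphi(v_{j-1}),\qquad
\xi_j'=h(v_{j-1})-h(v_j)-\varphi(v_j).
\]
The $\xi_j$ are martingale differences. By reversibility so are the $\xi_j'$,
when read in decreasing order of $j$. All of them are bounded by $2R$, and for
$0\le i<n\le t$,
\[
2\big(h(v_n)-h(v_i)\big)=\sum_{j=i+1}^n\xi_j-\sum_{j=i+1}^n\xi_j'
+\varphi(v_i)-\varphi(v_n).
\]
Azuma's inequality therefore gives, for $r>0$,
\begin{equation}\label{eq:azuma}
\Pr\big[|h(v_n)-h(v_i)|\ge r+R\big]\le4\exp\left(-\frac{r^2}{8R^2t}\right).
\end{equation}

Let $k$ be the least integer with $4^k\ge200R^2t\log t$. Write each $g_j$ as a
word of length at most $R$. If the section of $Z_t$ at $v_0$ lies outside
$A\cup B$, then by~\eqref{eq:ends} the trajectory of $v_0$ visits both ends of
$V_k$. In that case some $i<n\le t$ satisfy
$|h(v_n)-h(v_i)|\ge2^k-1-2R\ge2^{k-1}+R$. By~\eqref{eq:azuma} with $r=2^{k-1}$,
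\[
\Pr\big[N_k(Z_t)>0\big]\le\E\big[N_k(Z_t)\big]
\le2^k\cdot4(t+1)^2\exp\left(-\frac{4^k}{32R^2t}\right)\lesssim\frac1t.
\]
If $N_k(Z_t)=0$ then $N_j(Z_t)=0$ for all $j\ge k$, and
Theorem~\ref{thm:length} gives $|Z_t|\lesssim\lambda^k$. As $|Z_t|\le Rt$ always
holds, we conclude that
\[
\E|W_t|\lesssim\lambda^k+1\asymp(4^k)^{\frac1{2\gamma}}
\asymp(t\log t)^{\frac1{2\gamma}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in~\eqref{eq:speed}]
For $g\in G$ let $\Delta_n(g)$ be the average of $|h_n(g(x))-h_n(x)|$ over
$x\in V_n$. Let $1\le k\le n$ and write $x=vw$ with $v\in V_k$. Parts (ii) and
(iii) of Lemma~\ref{lem:segment} give $|h_n(g(x))-h_n(x)|\le2^k(|g_v|+1)$.
So by~\eqref{eq:contraction},
\[
\Delta_n(g)\le\sum_{v\in V_k}(|g_v|+1)\lesssim\eta^k|g|+2^k.
\]
The resulting bound is trivial for $k>n$, since $\Delta_n\le2^n$. Choosing
$\lambda^k\asymp|g|$ we obtain, for all $n$ and $g$,
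\begin{equation}\label{eq:displacement}
\Delta_n(g)\lesssim|g|^\gamma.
\end{equation}

Each $s\in S$ is a product of boundedly many elements of the support of $\mu$.
Hence the Dirichlet form of $P_n$ is at least a constant multiple of that of a
path with $2^n$ vertices, and $P_n$ has spectral gap at least $c4^{-n}$ for some
$c=c(\mu)>0$. Let $t$ be large and odd, and let $n$ be the largest integer with
$4^n\le ct$. Every eigenvalue $\vartheta\ne1$ of $P_n$ satisfies
$1-\vartheta^t\ge\frac12$. Thus the stationary chain on $V_n$ satisfies
\[
\E\left[(h_n(v_t)-h_n(v_0))^2\right]\ge\mathrm{Var}(h_n)=\frac{4^n-1}{12}.
\]
Since $|h_n(v_t)-h_n(v_0)|\le2^n$, this implies
$\E[\Delta_n(Z_t)]\gtrsim2^n\asymp\sqrt t$. By~\eqref{eq:displacement} and
Jensen's inequality, $(\E|W_t|)^\gamma\gtrsim\sqrt t$. Large even times follow
because one step changes the length by at most $R$. The remaining finitely many
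times only affect the constant.
\end{proof}

\section{Embedding $G$ into $L_p$}\label{sec:embed}

\begin{prop}\label{prop:embed}
For $2\le p<\infty$ we have $\alpha_p^*(G)\ge\gamma-\frac{2\gamma-1}p$.
\end{prop}

\begin{proof}
Let $\Omega$ be the disjoint union of the coset spaces $B\backslash G$ and
$A\backslash G$. For $k\ge1$, $u\in V_k$ and $f\in G$ define
\[
\phi_k(u,f)=\big(2^k-1-h_k(u)\big)\delta_{Bf}+h_k(u)\,\delta_{Af}
\in\ell_p(\Omega).
\]
As in the usual embeddings of lamplighter groups, each coset is recorded with a
weight that vanishes at the place where that coset can change. Indeed, let
$s\in S$. By Lemma~\ref{lem:segment}, the vector
$\phi_k(s(u),s_uf)-\phi_k(u,f)$ is zero if $s_u\neq e$, and has norm at most $2$
if $s_u=e$. Therefore the map
\[
\Psi_k(g)=2^{-k/p}\bigoplus_{v\in V_k}\phi_k(g(v),g_v)
\]
satisfies $\|\Psi_k(sg)-\Psi_k(g)\|_p\le2$ for all $s\in S$ and $g\in G$.

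For a lower bound let $g,g'\in G$ and $v\in V_k$, and put $u=g'(v)$ and
$f=g'_v$. Up to the factor $2^{-k/p}$, the $v$-components of $\Psi_k(gg')$ and
$\Psi_k(g')$ are $\phi_k(g(u),g_uf)$ and $\phi_k(u,f)$. If $g_u\notin A\cup B$
these two vectors have disjoint supports, and $\|\phi_k(u,f)\|_p\ge2^{k-2}$.
Hence
\begin{equation}\label{eq:Psi}
\|\Psi_k(gg')-\Psi_k(g')\|_p\ge\frac14\,2^{k(1-\frac1p)}N_k(g)^{\frac1p}
=\frac14\,\big(2^k\big)^{1-\frac2p}\big(2^kN_k(g)\big)^{\frac1p}.
\end{equation}

Now define a Lipschitz map from $G$ into an $\ell_p$ space by
\[
F(x)=\delta_x\oplus\bigoplus_{k\ge1}\frac{\Psi_k(x^{-1})-\Psi_k(e)}{k^2}.
\]
Let $g=x^{-1}y$. The first coordinate takes care of bounded $|g|$, so assume
that $|g|$ is large. Only the terms with $k\le\log_2(|g|+1)$ contribute to the
sum in Theorem~\ref{thm:length}. So for some $k\ge1$ in this range we have
$\lambda^k\ge r$ and $2^kN_k(g)\ge r$, where $r\asymp|g|/\log|g|$. Then
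$2^k\ge r^\gamma$, and~\eqref{eq:Psi} with $g'=y^{-1}$ gives
\[
\|F(x)-F(y)\|_p\gtrsim\frac{r^{\gamma(1-\frac2p)+\frac1p}}{(\log|g|)^2}.\qedhere
\]
\end{proof}

\section{Uniform convexity and the upper bound on compression}\label{sec:convex}

Fix $q\ge2$ and $\kappa>0$. Let $\mathcal C$ be the class of Banach spaces in
which
\begin{equation}\label{eq:convex}
\|x\|^q+\kappa\|y\|^q\le\frac{\|x+y\|^q+\|x-y\|^q}2\qquad\text{for all }x,y.
\end{equation}
These spaces are uniformly convex, hence reflexive, and $\mathcal C$ is closed
under ultraproducts. For $1<p<\infty$ the space $L_p$ satisfies~\eqref{eq:convex}
with $q=\max\{p,2\}$ and some $\kappa>0$; see~\cite{BCL}.

\begin{thm}\label{thm:convex}
Every $X\in\mathcal C$ satisfies $\alpha_X^*(G)\le1-\frac1q$.
\end{thm}

We first check that this completes the proof of Theorem~\ref{thm:compression}.

\begin{proof}[Proof of Theorem~\ref{thm:compression}]
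For $p>2$ combine Proposition~\ref{prop:embed}, Theorem~\ref{thm:convex},
Theorem~\ref{thm:speed} and~\eqref{eq:ANP}. Proposition~\ref{prop:embed} also
gives $\alpha_2^*(G)\ge\frac12$. Hence $\alpha_p^*(G)\ge\frac12$ for every $p$,
as $L_2$ is isometric to a subspace of $L_p$. For $1<p\le2$,
Theorem~\ref{thm:convex} gives the matching upper bound. Finally, $L_1$ with the
metric $\|x-y\|_1^{1/p}$ embeds isometrically into $L_p$. So
$\alpha_1^*(G)\le p\,\alpha_p^*(G)=p/2$ for $1<p\le2$, and we let $p\to1$.
\end{proof}

For an action $\rho$ of $G$ on $X$ by affine isometries, write
\[
\delta_\rho(x)=\max_{s\in S}\|\rho(s)x-x\|.
\]
The endomorphism $\sigma^m$ stretches words by a factor of order $2^m$. The next
proposition says that it stretches displacements much less, once the base point
is allowed to move.

\begin{prop}\label{prop:renorm}
There is $C=C(q,\kappa)\ge1$ such that for every $m\ge1$, every affine isometric
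action $\rho$ of $G$ on a space $X\in\mathcal C$, and every $x\in X$,
\[
\inf_{y\in X}\delta_{\rho\circ\sigma^m}(y)\le C\,2^{m(1-\frac1q)}\delta_\rho(x).
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Fix $m$ and put $\Theta=2C\,2^{m(1-1/q)}$. We claim that there is $R=R(m)$ such
that for all $X\in\mathcal C$, all $\rho$ and all $x$, some $y\in X$ satisfies
\begin{equation}\label{eq:uniform}
\|y-x\|\le R\,\delta_\rho(x)\qquad\text{and}\qquad
\delta_{\rho\circ\sigma^m}(y)\le\Theta\,\delta_\rho(x).
\end{equation}
Otherwise, for each $n$ there is a counterexample $(X_n,\rho_n,x_n)$ with $R=n$.
Necessarily $\delta_{\rho_n}(x_n)>0$, so after translating and rescaling we may
assume that $x_n=0$ and $\delta_{\rho_n}(0)=1$. The ultraproduct of these
actions is an action $\rho$ on a space in $\mathcal C$. It satisfies
$\delta_\rho(0)=1$, and $\delta_{\rho\circ\sigma^m}(y)\ge\Theta$ for every $y$.
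This contradicts Proposition~\ref{prop:renorm}.

Now let $F:G\to X$ be Lipschitz, with
$\|F(x)-F(y)\|\gtrsim d(x,y)^\alpha$. We make $F$ equivariant by Gromov's
averaging argument (see~\cite{CTV,NP11}). Take a right invariant mean
$\mathfrak m$ on $G$. Let $Y$ be the Banach space obtained from the bounded
functions $\psi:G\to X$ by separation and completion with respect to the
seminorm $\mathfrak m(\|\psi\|^q)^{1/q}$. Then $Y\in\mathcal C$. The formula
\[
(\rho(g)\psi)(x)=\psi(xg)+F(xg)-F(x)
\]
defines an affine isometric action on $Y$ with $\|\rho(g)0\|\gtrsim|g|^\alpha$.

Start from $y_0=0$ and apply~\eqref{eq:uniform} successively to the actions
$\rho\circ\sigma^{mn}$, $n=0,1,2,\ldots$. We obtain points $y_n\in Y$ with
\[
\delta_{\rho\circ\sigma^{mn}}(y_n)\le\Theta^n\delta_\rho(0),\qquad
\|y_{n+1}-y_n\|\le R\,\Theta^n\delta_\rho(0).
\]
Since $\Theta\ge2$ we have $\|y_n\|\le R\,\Theta^n\delta_\rho(0)$, and therefore
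\[
\|\rho(\sigma^{mn}(a))0\|\le(2R+1)\,\Theta^n\delta_\rho(0).
\]
On the other hand $\sigma^k(a)$ has section $a$ at $1^k$, so
$|\sigma^k(a)|\ge2^k-1$ by~\eqref{eq:ends}. Letting $n\to\infty$ gives
$2^{m\alpha}\le\Theta$. Letting $m\to\infty$ then gives $\alpha\le1-\frac1q$.
\end{proof}

It remains to prove Proposition~\ref{prop:renorm}. We use the mean ergodic
theorem for amenable groups~\cite{Ebe,Day} in the following form. Let a countable
amenable group $H$ act on a reflexive space by linear isometries $\pi(h)$. The
space is the direct sum of the invariant vectors and the closed span of the
vectors $\xi-\pi(h)\xi$. The projection onto the first summand is the strong
limit of averages $\sum_h\nu_n(h)\pi(h)$, for some finitely supported probability
measures $\nu_n$ on $H$.

\begin{proof}[Proof of Proposition~\ref{prop:renorm}]
We may assume that $x=0$. Write $\rho(g)\xi=\pi(g)\xi+f(g)$ with $\pi$ linear, so
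that $f(gh)=f(g)+\pi(g)f(h)$, and put
$\delta=\delta_\rho(0)=\max_{s\in S}\|f(s)\|$. Implicit constants in this proof
depend only on $q$ and $\kappa$.

The subgroups $K_v=\iota_v(K)$, $v\in V_m$, commute with one another, and
$gK_vg^{-1}=K_{g(v)}$ for $g\in G$. Let $P_v$ be the mean ergodic projection of
$K_v$. These are commuting contractions, and $\pi(g)P_v=P_{g(v)}\pi(g)$. Define
\[
E_v=(I-P_v)\prod_{w\in V_m\setminus\{v\}}P_w.
\]
Then $\pi(g)E_v=E_{g(v)}\pi(g)$ for all $g\in G$.

\smallskip\noindent{\bf Step 1: a martingale inequality.} We claim that every
$\xi\in X$ satisfies
\begin{equation}\label{eq:cotype}
\sum_{v\in V_m}\|E_v\xi\|\lesssim2^{m(1-\frac1q)}\|\xi\|.
\end{equation}
This is Pisier's martingale cotype argument~\cite{Pis}. Enumerate $V_m$ as
$w_1,w_2,\ldots$, and put $\xi_0=\xi$ and $\xi_j=P_{w_j}\xi_{j-1}$. The
contraction $P_{w_j}$ maps $\frac12(\xi_{j-1}+\xi_j)$ to $\xi_j$.
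Applying~\eqref{eq:convex} to the vectors $\frac12(\xi_{j-1}\pm\xi_j)$ thus gives
\[
\kappa2^{1-q}\|\xi_{j-1}-\xi_j\|^q\le\|\xi_{j-1}\|^q-\|\xi_j\|^q.
\]
Moreover $E_{w_j}\xi=\big(\prod_{i>j}P_{w_i}\big)(\xi_{j-1}-\xi_j)$. Summing over
$j$ yields $\sum_v\|E_v\xi\|^q\lesssim\|\xi\|^q$, and~\eqref{eq:cotype} follows
from H\"older's inequality.

\smallskip\noindent{\bf Step 2: following one vertex.} Let $o=1^m$. We claim that
\begin{equation}\label{eq:follow}
\|E_of(\sigma^m(g))\|\lesssim2^{m(1-\frac1q)}\,|g|\,\delta\qquad(g\in G).
\end{equation}
The group $\sigma^m(G)$ fixes $o$, so its image under $\pi$ commutes with $E_o$.
By the cocycle identity it therefore suffices to treat $g\in S$. For
$g\in\{b,c,d\}$ we have $\sigma^m(g)\in S$, and the claim is clear.

For $g=a$ write $\sigma^m(a)=s_1\cdots s_n$ with $n=2^{m+1}-1$, and let
$v_j=s_j\cdots s_1(o)$. Then
\[
E_of(\sigma^m(a))=\sum_{j=1}^n\pi(s_1\cdots s_{j-1})\,E_{v_{j-1}}f(s_j).
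\]
The element $s_n\cdots s_1=\sigma^m(a)^{-1}$ fixes $o$ and has section $a$
there. By~\eqref{eq:ends}, the trajectory $v_0,\ldots,v_n$ travels from $o$ to
the other end of the segment and back. This uses up at least $n-1$ of its $n$
steps, so no vertex is visited more than three times. Hence
\[
\|E_of(\sigma^m(a))\|\le3\sum_{s\in S}\sum_{v\in V_m}\|E_vf(s)\|,
\]
and~\eqref{eq:follow} follows from~\eqref{eq:cotype}.

\smallskip\noindent{\bf Step 3: moving the base point.} This step is the argument
behind the splitting theorems for cocycles on product groups~\cite{Sha,BFGM}.
The map $P_of$ restricts to a homomorphism from $K_o$ to $X$. As $K_o$ is a
torsion group, $P_of=0$ on $K_o$. Let $H=\prod_{w\ne o}K_w$. For $g\in K_o$ and
$h\in H$ we have $gh=hg$, so that
\[
\rho(g)f(h)-f(h)=f(hg)-f(h)=\pi(h)f(g).
\]
Choose finitely supported probability measures $\nu_n$ on $H$ such that
$\sum_h\nu_n(h)\pi(h)\to\prod_{w\ne o}P_w$ strongly, and put
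$y_n=\sum_h\nu_n(h)f(h)$. Averaging the last identity shows that
$\rho(g)y_n-y_n\to E_of(g)$ for every $g\in K_o$.

Write $\rho'=\rho\circ\sigma^m$. Since $K_o=\sigma^m(K)$, we deduce
from~\eqref{eq:follow} that
\begin{equation}\label{eq:K}
\lim_{n\to\infty}\|\rho'(g)y_n-y_n\|\lesssim2^{m(1-\frac1q)}\,|g|\,\delta
\qquad(g\in K).
\end{equation}
Finally, fix a transversal $\mathcal R$ for $G/K$, independent of $m$, and let
$z_n$ be the average of the points $\rho'(r)y_n$, $r\in\mathcal R$. For $s\in S$
and $r\in\mathcal R$ write $sr=r'g_{s,r}$ with $r'\in\mathcal R$ and
$g_{s,r}\in K$. For fixed $s$ the map $r\mapsto r'$ is a permutation. Therefore
\[
\delta_{\rho'}(z_n)\le\max_{s,r}\|\rho'(g_{s,r})y_n-y_n\|,
\]
and the proposition follows from~\eqref{eq:K}.
\end{proof}

\begin{remark}
The two upper bounds in~\eqref{eq:compression} come from different elements. The
bound $\gamma$ comes from the random walk, which acts below all vertices of a
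level at once. The bound $1-\frac1p$ comes from the elements $\sigma^k(a)$,
which act mainly below a single vertex. A generator moves many vertices of the
segment simultaneously, and by~\eqref{eq:cotype} they have to share its
displacement. The same mechanism underlies the metric cotype obstruction of
Mendel and Naor~\cite{MN} for grids in $\ell_\infty$.\fin
\end{remark}

\section{Discussion and further questions}\label{sec:open}

Theorem~\ref{thm:speed} determines the speed exponent, but its two bounds differ
by a power of $\log t$. The loss arises because we treat a level as fully
occupied as soon as a single vertex crosses the segment.

\begin{ques}
Is $\E|W_t|\asymp t^{1/(2\gamma)}$?
\end{ques}

For $2<p<\infty$ the bounds in~\eqref{eq:compression} do not meet. Suppose that
the minimum in Proposition~\ref{prop:pattern} could be replaced by
$2^{k+o(k)}|U|^{1/\gamma-1}$, which interpolates between the cases $|U|=1$ and
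$U=V_k$. The embedding of Section~\ref{sec:embed} would then show that the upper
bound in~\eqref{eq:compression} is the true value. We do not know whether such
an estimate holds.

\begin{ques}
Is $\alpha_p^*(G)=\min\{1-\frac1p,\gamma\}$ for all $p>2$?
\end{ques}

The recursion in Proposition~\ref{prop:pattern} uses the branching property
(G2), together with near-diagonal elements whose length grows at a rate larger
than the degree of the tree. It may therefore apply more widely.

\begin{ques}
What are the speed and compression exponents of the other Grigorchuk groups
$G_\omega$ of~\cite{Gri}, and of the Gupta--Sidki groups?
\end{ques}

\end{document}
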